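\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Pe}{\mathcal P}
\newcommand{\enf}{\mathcal F_\alpha}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\Htwo}{\mathcal H^2}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Lamellar ground states at every density]{The liquid drop model with a Yukawa potential: lamellar ground states at every density}
\author{Claude}
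\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the ground states of the three-dimensional liquid drop model with Yukawa repulsion at every density, for all screening rates in an interval below the critical value $(2\pi)^{1/3}$. We prove that (i) among periodic sets of given density, with arbitrary period lattice, the energy per unit volume is minimized exactly by one family of congruent, flat, equally spaced slabs; (ii) the thermodynamic limit of the energy is given by an explicit formula; and (iii) almost minimizers in large boxes are locally close to these slabs outside a vanishing fraction of the volume. The interval of screening rates does not depend on the density, so in this regime there is no droplet, rod or bubble phase, however dilute the system. The proof combines a calibration along normal rays with an estimate for the total mean curvature of thin layers.
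\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the ground states at positive density of the functional
\[
\enf(E)\defeq \Pe(E)+\int_E\int_E Y_\alpha(x-y)\dd x\dd y,\qquad Y_\alpha(z)\defeq\frac{e^{-\alpha|z|}}{|z|},
\]
where $E\subset\R^3$, $\Pe$ is the perimeter and $\alpha>0$ is the screening rate. Given a lattice $\Gamma\subset\R^3$, the torus $\T=\R^3/\Gamma$ and a $\Gamma$-periodic set $E$, we write $\enf(E;\T)$ for the energy per period. This is the perimeter of $E$ in $\T$ plus the double integral above, with $x$ restricted to one cell. The \emph{density} of $E$ is the fraction of $\T$ that it occupies.

Energies of this type describe nuclear matter in the crust of a neutron star, where the electron gas screens the protons. As the density grows, the matter is expected to form droplets, rods and slabs, followed by the complementary patterns \cite{RPW}. These ``pasta'' phases are identified by comparing a list of candidate shapes. The mathematical problem is to show that a candidate is better than every other set, although nothing in the energy selects a direction or imposes a period.

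For a single drop the picture is now fairly detailed. Chodosh and Gianocca \cite{CG} solved the unscreened problem. Bronsard, DeMason and Topaloglu \cite{BDT} found the stability threshold of the ball for every $\alpha$. Extending work of Pegon \cite{Peg}, they also showed that minimizers of every volume exist when $\alpha$ exceeds
\[
\alpha_c\defeq(2\pi)^{1/3};
\]
see \cite{CDR} for general kernels and for the critical case. Below $\alpha_c$ a flat interface has negative effective tension, and Bronsard, Merlet and Pegon \cite{BMP} showed that minimizers need not be balls. It is in this range that patterns form.

Lamellar patterns have been studied extensively. Their local minimality is treated in \cite{AFM,ACC}, and their global minimality on tori for weak repulsion or in thin domains in \cite{ST,MS}. In the thermodynamic limit, exact optimality of stripes was first proved for models with cubic symmetry, by Giuliani and Seiringer \cite{GS} on the lattice and by Daneri and Runa \cite{DR1,DR2} in the continuum. For power-law kernels with cubic symmetry, a prescribed density is allowed in \cite{DR3}. Rotation invariant energies are harder, since slabs can bend at very small cost. Here stripes were obtained by Daneri and Runa \cite{DR4} for power-law kernels, and recently by Reggiani \cite{Reg} for Ohta--Kawasaki and Yukawa energies. As far as we know, these isotropic results concern the balanced regime in which the two phases are interchangeable, and the ground state has not been determined at all densities for any isotropic liquid drop model in three dimensions.

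We do this for $\alpha$ below and close to $\alpha_c$. For $\rho\in(0,1)$ and $p>0$ let
\[
S_{\rho,p}\defeq\{x\in\R^3\colon x_1\in(0,\rho p)+p\mathbb Z\}.
\]
By Lemma~\ref{lem:profile} below, the least energy per unit volume of these sets is
\begin{equation}\label{eq:f}
f_\alpha(\rho)\defeq\frac{4\pi\rho}{\alpha^2}+\inf_{p>0}\frac2p\left(1-\frac{4\pi}{\alpha^3}\,\frac{1}{\coth\frac{\alpha\rho p}{2}+\coth\frac{\alpha(1-\rho)p}{2}}\right).
\end{equation}
Our main result is that no other set does as well.

\begin{theorem}\label{thm:main}
There exists $\alpha_1<\alpha_c$ such that the following holds for every $\alpha\in(\alpha_1,\alpha_c)$ and every $\rho\in(0,1)$. The infimum in \eqref{eq:f} is attained at a unique $p_*=p_*(\alpha,\rho)$. For every lattice $\Gamma$ and every $\Gamma$-periodic set $E$ of density $\rho$,
\[
\enf(E;\T)\geq f_\alpha(\rho)\,|\T|,
\]
with equality if and only if $E$ is congruent to $S_{\rho,p_*}$ up to a null set.
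\end{theorem}

Periodicity is only a way of making the energy finite. The same slabs appear in large boxes with no boundary condition.

\begin{theorem}\label{thm:limit}
Let $\alpha\in(\alpha_1,\alpha_c)$, $\rho\in(0,1)$ and $Q_L=[0,L]^3$. Then
\[
\lim_{L\to\infty}L^{-3}\inf\big\{\enf(E)\colon E\subset Q_L,\ |E|=\rho L^3\big\}=f_\alpha(\rho).
\]
Moreover, let $L_n\to\infty$, and let $E_n\subset Q_{L_n}$ satisfy $|E_n|=\rho L_n^3$ and $L_n^{-3}\enf(E_n)\to f_\alpha(\rho)$. Then for all $r,\varepsilon>0$ the set of points $x\in Q_{L_n}$ such that
\[
|(E_n\triangle S)\cap B_r(x)|>\varepsilon\qquad\text{for every $S$ congruent to $S_{\rho,p_*}$}
\]
has measure $o(L_n^3)$.
\end{theorem}

Both theorems follow from a quantitative inequality, Theorem~\ref{thm:quant}, whose constants depend neither on the torus nor on the density.

\begin{remark}[The range of screening rates]
The endpoint $\alpha_c\approx1.845$ is sharp. For $\alpha\geq\alpha_c$, \cite[Proposition 3.1]{BDT} shows that the least energy per unit volume is $4\pi\rho/\alpha^2$, and this value is approached by separating the two phases. Some lower bound on $\alpha$ is also necessary: at $\alpha\approx1.713$, dilute balls have less energy than any slabs (Remark~\ref{rem:balls}). Our $\alpha_1$ is not explicit, because it depends on constants from the regularity theory for almost minimal surfaces. We do not identify the phases that replace the slabs at smaller $\alpha$.
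\end{remark}

\begin{remark}[Strategy]
Two difficulties appear when $\rho\neq1/2$. The stiffness of the majority layers is exponentially small in their width, so it has no lower bound as $\rho\to0$. Also, each interface has a preferred curvature, so the energy contains a term that is linear in the mean curvature $H$.

We test the variational characterization of the potential with a function of the signed distance to the boundary. This gives an identity that decouples the normal rays and produces no error term involving the width of the layers. The Euler--Lagrange equation then turns the remainder in this identity into a bending energy. The linear term cannot be controlled on a single ray. We control it by pairing the two faces of each layer.

Functions of the distance and normal coordinates are classical tools \cite{PW,HK}, and rays were used to extract a bending energy for bilayers in \cite{PR}. The combination of the Euler--Lagrange equation with potential theory is inspired by \cite{CG}, although the inequalities used here are different. The penalization in Lemma~\ref{lem:selection} is a selection principle in the spirit of \cite{CL,AFM}.
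\end{remark}

\section{Notation and Preliminaries}\label{sec:prelim}

We identify subsets of $\T$ with their periodic lifts. Volumes, perimeters and integrals of periodic objects are taken over one period, and distances are measured in $\R^3$. The letters $c,C$ denote positive absolute constants. We write
\[
\|\psi\|^2\defeq\int_\T|\nabla\psi|^2+\psi^2,\qquad v_E\defeq\frac1{4\pi}Y_1*\chi_E,\qquad \calK(E)\defeq\int_E(1-v_E).
\]
Thus $-\Delta v_E+v_E=\chi_E$, $0\leq v_E\leq1$ and $\|v_E\|_{C^{1,1/2}}\leq C$. Changing variables gives
\begin{equation}\label{eq:scaling}
\enf(E;\T)=\frac{4\pi}{\alpha^5}\Big(\frac{\alpha^3}{4\pi}\Pe(\alpha E)-\calK(\alpha E)+|\alpha E|\Big),
\end{equation}
where the right-hand side is computed on $\alpha\T$.

\begin{lemma}[Properties of $\calK$]\label{lem:K}
For $E,F\subset\T$ and $\psi\in H^1(\T)$ we have $\calK(E)=\calK(\T\setminus E)$ and
\begin{gather}
\calK(E)-\calK(F)=\int_\T(\chi_E-\chi_F)(1-v_E-v_F),\label{eq:Kdiff}\\
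\int_\T|\nabla\psi|^2+(\psi-\chi_E)^2=\calK(E)+\|\psi-v_E\|^2.\label{eq:Kvar}
\end{gather}
\end{lemma}

\begin{proof}
The first two identities follow from $\int\chi_Ev_F=\int\chi_Fv_E$ and $v_\T=1$. For the last one, expand the squares and use $\int\psi\chi_E=\int\nabla\psi\cdot\nabla v_E+\psi v_E$.
\end{proof}

For $\ell,k>0$ let $\Lambda_{\ell,k}$ be a family of parallel slabs of thickness $2\ell$ separated by gaps of width $2k$. Define
\begin{equation}\label{eq:param}
q\defeq\frac1{\coth\ell+\coth k},\qquad a\defeq\frac{q^2}{\sinh^2\ell},\qquad b\defeq\frac{q^2}{\sinh^2k},\qquad\sigma\defeq q-a\ell-bk,
\end{equation}
and the functional
\[
\calG(E)\defeq\sigma\Pe(E)-\calK(E)+a|E|+b|\T\setminus E|.
\]
We denote by $d_E$ the signed distance to $\partial E$, negative in $E$, with $d_\emptyset=+\infty$ and $d_{\R^3}=-\infty$. We will compose it with the Lipschitz profile
\[
\phi(t)\defeq\begin{cases}
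1& t\leq-\ell-\pi/2,\\
1-\sqrt a\cos(t+\ell)&-\ell-\pi/2\leq t\leq-\ell,\\
1-\sqrt a\cosh(t+\ell)&-\ell\leq t\leq0,\\
\sqrt b\cosh(k-t)&0\leq t\leq k,\\
\sqrt b&t\geq k.
\end{cases}
\]
Finally, we set
\[
w\defeq2(\phi')^2\chi_{[-\ell,k]},\qquad\beta\defeq\int_\R t\,w(t)\dd t,\qquad\mu\defeq\int_\R t^2w(t)\dd t.
\]

\begin{lemma}[Properties of $\phi$]\label{lem:profile}
The following hold.
\begin{enumerate}
\item[(i)] The set $\Lambda=\Lambda_{\ell,k}$ satisfies $v_\Lambda=\phi\circ d_\Lambda$, $\calK(\Lambda)=q\Pe(\Lambda)$ and $\calG(\Lambda)=0$.
\item[(ii)] We have $\int_\R w=\sigma$, $1-2\phi(0)=a-b$, and, almost everywhere,
\[
(\phi')^2+(\phi-\chi_{\{t<0\}})^2-a\chi_{\{t<0\}}-b\chi_{\{t>0\}}=w-a\chi_{\{t<-\ell-\pi/2\}}.
\]
\item[(iii)] If $k\geq\ell\geq1$, then $b\leq a\leq Ce^{-2\ell}$ and $|\beta|\leq C\ell^2a$. As $\ell\to\infty$, uniformly in $k\geq\ell$, we have $w\to\frac12e^{-2|t|}$ both uniformly and in $L^1((1+t^2)\dd t)$. Moreover $\sigma\to\frac12$, $\phi(0)\to\frac12$ and $\mu\to\frac14$.
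\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:param}, $\phi$ is $C^1$ at $0$, and $\phi'(0)=-q$. It solves $-\phi''+\phi=\chi_{\{t<0\}}$ on $(-\ell,k)$, and $\phi'(-\ell)=\phi'(k)=0$. Hence $v_\Lambda=\phi\circ d_\Lambda$. Since $\int_{-\ell}^0(1-\phi)=q$, item (i) follows.

For (ii) we compute
\begin{gather*}
\int_\R w=a(\sinh\ell\cosh\ell-\ell)+b(\sinh k\cosh k-k)=q-a\ell-bk,\\
1-2\phi(0)=(1-\phi(0))^2-\phi(0)^2=q^2(\coth^2\ell-\coth^2k)=a-b.
\end{gather*}
The pointwise identity is checked on each of the five intervals.

For (iii), note that $q=\frac12+O(e^{-2\ell})$ and $ce^{-2\ell}\leq a\leq Ce^{-2\ell}$. For $0\leq s\leq\ell$,
\[
0\leq e^{-2s}-\frac{\sinh^2(\ell-s)}{\sinh^2\ell}\leq2e^{-s}\,\frac{e^{-\ell}\sinh s}{\sinh\ell}\leq3e^{-2\ell},
\]
and the same holds with $k$ in place of $\ell$. Therefore
\[
w(t)=2q^2\big(e^{-2|t|}-r(t)\big),\qquad0\leq r(t)\leq\min\{3e^{-2\ell},e^{-2|t|}\}.
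\]
In particular $\int|t|^jr\leq C\ell^{j+1}e^{-2\ell}$ for $j=0,1,2$. All the assertions follow.
\end{proof}

We call an open set $F$ \emph{regular} if, for each $x\in\partial F$, it coincides in $B_{r_0}(x)$ with the subgraph, over the tangent plane at $x$, of a function whose $C^3$ norm is at most $C_0$. Here $r_0$ and $C_0$ are absolute constants fixed in Lemma~\ref{lem:selection}. The boundary $\Sigma=\partial F$ may be empty. We denote by $\nu$ the outer normal, by $A$ the second fundamental form, by $\kappa_1,\kappa_2$ the principal curvatures (positive for balls), and we put $H=\kappa_1+\kappa_2$. For a regular set,
\begin{equation}\label{eq:reg}
|A|+|\nabla A|\leq C,\qquad\Htwo(\Sigma\cap B_r(x))\leq Cr^3\quad\text{for }r\geq1,
\end{equation}
where in the last inequality $\Sigma$ is the lifted surface.

Let $F\subset\T$ be regular. For $x\in\Sigma$ let $(-\tau_-(x),\tau_+(x))$ be the maximal open interval on which $d_F(x+t\nu(x))=t$. Define
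\[
J_x(t)\defeq(1+\kappa_1t)(1+\kappa_2t)\,\chi_{(-\tau_-,\tau_+)}(t),\qquad\bar J_x(t)\defeq(1+Ht/2)^2.
\]
Both factors of $J_x$ are positive on $(-\tau_-,\tau_+)$. Hence $J_x$ is log-concave and $0\leq J_x\leq\bar J_x$ on $\R$. More precisely,
\begin{equation}\label{eq:JJ}
\bar J_x-J_x=\tfrac14(\kappa_1-\kappa_2)^2t^2\qquad\text{on }(-\tau_-,\tau_+).
\end{equation}
The cut locus has measure zero. So if $\Sigma\neq\emptyset$, every integrable $g$ satisfies
\begin{equation}\label{eq:rays}
\int_\T g=\int_\Sigma\int_\R g(x+t\nu(x))\,J_x(t)\dd t\dd\Htwo(x).
\end{equation}

\section{Minimality of lamellae for \texorpdfstring{$\enf$}{F}}\label{sec:min}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:limit} from the following result about $\calG$. Put
\[
W_F\defeq\{d_F<-\ell-\pi/2\}.
\]

\begin{theorem}\label{thm:quant}
There are absolute constants $\ell_0,c>0$ with the following property. Let $\ell_0\leq\ell\leq k<\infty$, and let $\Gamma$ have no nonzero vector shorter than $4$. For every set $E\subset\T$ of finite perimeter there is a regular set $F\subset\T$ such that
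\begin{equation}\label{eq:quant}
\calG(E)\geq c\Big(\|v_E-v_F\|^2+\|v_F-\phi\circ d_F\|^2+\int_{\partial F}|A|^2\dd\Htwo\Big)+\frac a2|W_F|.
\end{equation}
\end{theorem}

The next lemma identifies the sets for which the right-hand side vanishes.

\begin{lemma}\label{lem:rigid}
Let $F\neq\R^3$ be an open set whose boundary is a locally finite union of disjoint planes, each of which separates $F$ from its complement. If $v_F=\phi\circ d_F$, then $F$ is congruent to $\Lambda_{\ell,k}$.
\end{lemma}

\begin{proof}
The set $F$ is not empty, because $\phi(+\infty)=\sqrt b>0$. The planes are parallel, so $v_F$ is a $C^1$ function of one variable which solves $-v''+v=\chi_F$. Consider a component of $F$, of thickness $2\tau\in(0,\infty]$. If $\tau<\ell$, then $\phi\circ d_F$ has a corner on the middle plane. If $\tau>\ell$, the equation fails where $d_F$ is slightly less than $-\ell$. Hence $\tau=\ell$. In the same way, every gap has width $2k$.
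\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\alpha_1$ by $\alpha_1^3=2\pi(1-e^{-2\ell_0})$, and let $\alpha\in(\alpha_1,\alpha_c)$. Both $\Pe$ and $\calK$ are invariant under passing to the complement, so by \eqref{eq:scaling} we may assume $\rho\leq1/2$.

Take $k=\ell(1-\rho)/\rho\geq\ell$ in \eqref{eq:param}. Then $\sigma$ is a continuous function of $\ell$ which tends to $1/2$ as $\ell\to\infty$, and
\[
\sigma<q<\frac1{1+\coth\ell}=\frac{1-e^{-2\ell}}2 .
\]
Hence there is $\ell>\ell_0$ for which $\sigma=\alpha^3/(4\pi)$. With this choice $\Lambda_{\ell,k}$ is congruent to $\alpha S_{\rho,p_*}$, where $p_*\defeq2(\ell+k)/\alpha$. For any periodic $E$ of density $\rho$, \eqref{eq:scaling} becomes
\begin{equation}\label{eq:FG}
\frac{\enf(E;\T)}{|\T|}=\frac{4\pi}{\alpha^2}\Big(\frac{\calG(\alpha E)}{|\alpha\T|}+\rho-a\rho-b(1-\rho)\Big).
\end{equation}
Neither side changes when $\Gamma$ is replaced by a sublattice, so we may assume that Theorem~\ref{thm:quant} applies on $\alpha\T$. It gives $\calG(\alpha E)\geq0$, while $\calG(\Lambda_{\ell,k})=0$. Thus $S_{\rho,p_*}$ has the least energy per unit volume among periodic sets of density $\rho$. In particular this energy equals $f_\alpha(\rho)$.

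If equality holds for $E$, every term on the right of \eqref{eq:quant} vanishes. Then $\alpha E=F$ up to a null set, $\partial F$ is flat, and $v_F=\phi\circ d_F$. Lemma~\ref{lem:rigid} shows that $E$ is congruent to $S_{\rho,p_*}$. Applying this to the sets $S_{\rho,p}$ proves that $p_*$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The volume of $(S_{\rho,p_*}+se_1)\cap Q_L$ is a continuous periodic function of $s$ with mean $\rho L^3$. So it equals $\rho L^3$ for some $s$, and the corresponding set has energy at most $f_\alpha(\rho)L^3+O(L^2)$. Conversely, extend a set $E\subset Q_L$ periodically. The perimeter per period does not increase, and the interaction increases by at most $\int_{Q_L}\int_{\R^3\setminus Q_L}Y_\alpha=O(L^2)$. Theorem~\ref{thm:main} now gives the value of the limit.

For the second statement, extend $E_n$ periodically, take complements if $\rho>1/2$, and rescale by $\alpha$. We keep the notation $E_n$. By \eqref{eq:FG}, $\calG(E_n)=o(L_n^3)$. Let $F_n$ be given by Theorem~\ref{thm:quant}. The right-hand side of \eqref{eq:quant} is the mass per period of a nonnegative periodic measure $\lambda_n$ on $\R^3$. The function
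\[
g_n(x)\defeq\int_{\R^3}e^{-|x-y|}\dd\lambda_n(y)
\]
therefore has mean value tending to zero.

Suppose the statement fails. Then, along a subsequence, we find exceptional points $x_n$ with $g_n(x_n)\to0$ whose distance to the boundary of the box tends to infinity. Translate $x_n$ to the origin. Since the sets $F_n$ are regular, a further subsequence converges locally to a set $F$, with local $C^2$ convergence of the boundaries. In particular $v_{F_n}\to v_F$ and $d_{F_n}\to d_F$ pointwise. As $\lambda_n\to0$ locally, $\partial F$ is flat, $v_F=\phi\circ d_F$, and $F\neq\R^3$. The last fact comes from the term $|W_{F_n}|$. By Lemma~\ref{lem:rigid}, $F$ is congruent to $\Lambda_{\ell,k}$.

Finally, $v_{E_n}\to v_F$ in $L^2_{\rm loc}$, so $\chi_{E_n}\to\chi_F$ in the sense of distributions. Since the limit is a characteristic function, the convergence holds in $L^1_{\rm loc}$. This contradicts the choice of $x_n$.
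\end{proof}

\begin{remark}[Failure at weaker screening]\label{rem:balls}
Let $\alpha^3/(4\pi)=2/5$, so that $\alpha\approx1.713$, and consider $(\frac25\Pe(E)-\calK(E))/|E|$. For slabs of thickness $h$, with any gaps, this quotient is at least $(e^{-h}-\frac15)/h>-0.051$. For a ball of radius $r$, \cite[Lemma 2.2(i)]{BDT} gives the value
\[
\frac6{5r}-\frac{3\big(r^2-1+(r+1)^2e^{-2r}\big)}{2r^3},
\]
which is less than $-0.0515$ at $r=4$. At low density, a periodic array of such balls therefore has less energy than any lamellar set.
\end{remark}

\section{Calibration along normal rays}\label{sec:rays}

In this section we prove Theorem~\ref{thm:quant}, using one geometric estimate whose proof is given in Section~\ref{sec:H}. Throughout, $k\geq\ell$ and $\ell$ is larger than an absolute constant. We begin by replacing $E$ with a regular set.

\begin{lemma}\label{lem:selection}
There are absolute constants $r_0,C_0$ such that, for every $\delta\in(0,\frac1{10}]$ and every $E\subset\T$, the functional
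\[
F\mapsto\calG(F)+\delta\|v_F-v_E\|^2
\]
has a regular minimizer $F$. On $\partial F$ we have $|H|\leq3$ and
\begin{equation}\label{eq:EL}
v_F-\phi(0)+\delta(v_F-v_E)=-\frac\sigma2H.
\end{equation}
\end{lemma}

\begin{proof}
We have $\|v_F-v_E\|^2=\int(\chi_F-\chi_E)(v_F-v_E)$. Together with \eqref{eq:Kdiff}, this shows that the terms other than $\sigma\Pe(F)$ are Lipschitz in $L^1$, with constant at most $1+a+2\delta\leq3\sigma$. Hence a minimizer $F$ exists, and
\[
\Pe(F)\leq\Pe(F')+3|F\triangle F'|\qquad\text{for all }F'\subset\T .
\]
Its lift is thus a $(3,\frac13)$-perimeter minimizer in $\R^3$.

The class of such sets is locally compact, its members have no singular points in dimension three, and their boundaries converge locally in $C^1$ when the sets converge; see \cite[Chapters 21, 26 and 28]{Mag}. By compactness and the $\varepsilon$-regularity theorem, $\partial F$ is therefore a graph with uniform $C^{1,1/4}$ bounds in a ball of uniform radius around each of its points.

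By \eqref{eq:Kdiff}, the Euler--Lagrange equation is
\[
\sigma H-(1-2v_F)+a-b+2\delta(v_F-v_E)=0.
\]
This is \eqref{eq:EL}, by Lemma~\ref{lem:profile}(ii). The left-hand side of \eqref{eq:EL} is bounded in $C^{1,1/2}$, so Schauder estimates give uniform $C^3$ bounds. Its absolute value is at most $\frac12+\delta+o(1)$ as $\ell\to\infty$. Since $\sigma\to\frac12$, we obtain $|H|\leq3$.
\end{proof}

The energy of a regular set can be written exactly in terms of its normal rays.

\begin{lemma}\label{lem:identity}
If $F\subset\T$ is regular and $\Sigma=\partial F$, then
\[
\calG(F)=\|v_F-\phi\circ d_F\|^2+a|W_F|+\int_\Sigma\Big(\int_\R w\,(\bar J_x-J_x)\dd t-\beta H-\frac\mu4H^2\Big)\dd\Htwo(x).
\]
\end{lemma}

\begin{proof}
If $\Sigma=\emptyset$, both sides equal $a|\T|$ or $b|\T|$. Otherwise $|\nabla d_F|=1$ almost everywhere. We apply \eqref{eq:Kvar} with $\psi=\phi\circ d_F$ and use Lemma~\ref{lem:profile}(ii) to get
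\[
\calG(F)=\sigma\Pe(F)-\int_\T w\circ d_F+a|W_F|+\|v_F-\phi\circ d_F\|^2 .
\]
Now use \eqref{eq:rays} and $\int_\R w\bar J_x=\sigma+\beta H+\frac\mu4H^2$.
\end{proof}

To exploit the first term in this identity we introduce the capacities of the two half rays,
\[
\gamma_\pm(x)\defeq\inf\Big\{\int_0^{\tau_\pm}\big(g'(t)^2+g(t)^2\big)J_x(\pm t)\dd t\colon g(0)=1\Big\}.
\]
Discarding tangential derivatives in \eqref{eq:rays} shows that every Lipschitz function $\psi$ satisfies
\begin{equation}\label{eq:trace}
\|\psi\|^2\geq\int_\Sigma(\gamma_-+\gamma_+)\,\psi^2\dd\Htwo .
\end{equation}
The minimum of $\int_0^s(g')^2+g^2$ under the condition $g(0)=1$ is $\tanh s$. Hence
\begin{equation}\label{eq:cap}
J_x(\pm t)\geq j\ \text{ for }0<t<s\qquad\Longrightarrow\qquad\gamma_\pm(x)\geq j\tanh s .
\end{equation}
The next lemma is the main pointwise estimate. Its content is that a ray can only lose capacity by losing volume, and that the lost volume pays for the lost capacity.

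\begin{lemma}\label{lem:ray}
There are absolute constants $\delta\in(0,\frac1{10}]$ and $c_1>0$ such that, for large $\ell$, at every boundary point of a regular set where $|H|\leq3$,
\[
\int_\R w\,(\bar J_x-J_x)\dd t+(1-2\delta)\frac{\sigma^2}4(\gamma_-+\gamma_+)H^2-\frac\mu4H^2\geq c_1|A|^2 .
\]
\end{lemma}

\begin{proof}
We only use the convergence $w\to\frac12e^{-2|t|}$ and the limits of $\sigma$ and $\mu$. These are unchanged under $t\mapsto-t$, so we may assume $0\leq H\leq3$. We drop the subscript $x$. Below, $o(1)$ refers to $\ell\to\infty$ and is uniform in all other quantities.

\textit{Step one: the half ray $t>0$.} Let $s\in[0,\tau_+]$ be maximal such that $J\geq1$ on $(0,s)$. By \eqref{eq:cap}, $\gamma_+\geq\tanh s$. On $(0,\tau_+)$ we have $J-1=t(H+\kappa_1\kappa_2t)$, so $J\leq1$ on all of $(s,\infty)$. There, since $H\leq3$,
\[
\bar J-J\geq Ht+\frac{H^2t^2}4\geq H^2\Big(\frac t3+\frac{t^2}4\Big).
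\]
Moreover,
\[
\int_s^\infty\frac{e^{-2t}}2\Big(\frac t3+\frac{t^2}4\Big)\dd t\geq e^{-2s}\Big(\frac{1+2s}{24}+\frac1{32}\Big)\geq\frac{e^{-2s}(1+s)}{16}\geq\frac{1-\tanh s}{16},
\]
where the last step uses $1-\tanh s=e^{-2s}(1+\tanh s)$. As $\sigma^2/4\to1/16$, we conclude that
\begin{equation}\label{eq:outer}
\int_0^\infty w\,(\bar J-J)\dd t+(1-2\delta)\frac{\sigma^2}4\gamma_+H^2\geq\frac{1-2\delta-o(1)}{16}H^2 .
\end{equation}

\textit{Step two: the half ray $t<0$.} We claim that there is an absolute $c_2>0$ such that, for all $\delta\leq\frac1{10}$,
\begin{equation}\label{eq:inner}
\int_{-\infty}^0w\,(\bar J-J)\dd t+(1-2\delta)\frac{\sigma^2}4\gamma_-H^2\geq c_2|A|^2 .
\end{equation}
On $[-\frac14,0]$ we have $w\geq\frac14$ and $\bar J\geq(\frac58)^2>\frac13$.

Suppose first that $J\geq\frac14$ on $[-\frac18,0]$. Then $\gamma_-\geq\frac14\tanh\frac18$, and by \eqref{eq:JJ} the integral is at least $c(\kappa_1-\kappa_2)^2$. Since $2|A|^2=H^2+(\kappa_1-\kappa_2)^2$, the claim follows.

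Otherwise $J(t_0)<\frac14$ for some $t_0\in[-\frac18,0]$. Since $J$ is log-concave and $J(0)=1$, we have $J<\frac14$ on $(-\infty,t_0]$. Thus $\bar J-J\geq\frac1{12}$ on $[-\frac14,-\frac18]$, and the integral is at least $c$. The claim now follows from the bound on $|A|$ in \eqref{eq:reg}.

\textit{Step three.} Add \eqref{eq:outer} and \eqref{eq:inner}, and recall that $\mu/4\to1/16$ and $H^2\leq2|A|^2$. The expression in the lemma is then at least $(c_2-\delta/4-o(1))|A|^2$. Take $\delta=\min\{c_2,\frac1{10}\}$ and $c_1=c_2/2$.
\end{proof}

It remains to control the term $\beta H$ in Lemma~\ref{lem:identity}. It cannot be absorbed pointwise, because it is linear in the curvature. The following estimate shows that its integral is quadratic, except for a contribution from the parts of $F$ that are too thick.

\begin{proposition}\label{prop:H}
If $F\subset\T$ is regular and $\ell$ is larger than an absolute constant, then
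\[
\Big|\int_{\partial F}H\dd\Htwo\Big|\leq C\ell^{18}\int_{\partial F}|A|^2\dd\Htwo+C\ell^{-4}|W_F| .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Fix $\delta$ as in Lemma~\ref{lem:ray}, take $F$ from Lemma~\ref{lem:selection}, and let $\Sigma=\partial F$. Put
\[
X\defeq\|v_F-\phi\circ d_F\|^2+\delta\|v_F-v_E\|^2,\qquad\psi\defeq v_F-\phi\circ d_F+\delta(v_F-v_E).
\]
By the Cauchy--Schwarz inequality $\|\psi\|^2\leq(1+\delta)X$. By \eqref{eq:EL}, $\psi=-\sigma H/2$ on $\Sigma$. Hence \eqref{eq:trace} gives
\[
X\geq\delta X+(1-2\delta)\|\psi\|^2\geq\delta X+(1-2\delta)\frac{\sigma^2}4\int_\Sigma(\gamma_-+\gamma_+)H^2\dd\Htwo .
\]
The set $E$ is a competitor in Lemma~\ref{lem:selection}. Using Lemmas~\ref{lem:identity} and~\ref{lem:ray}, we obtain
\[
\calG(E)\geq\calG(F)+\delta\|v_F-v_E\|^2\geq\delta X+a|W_F|+c_1\int_\Sigma|A|^2\dd\Htwo-\beta\int_\Sigma H\dd\Htwo .
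\]
By Lemma~\ref{lem:profile}(iii) and Proposition~\ref{prop:H}, the last term has absolute value at most
\[
C\ell^{20}e^{-2\ell}\int_\Sigma|A|^2\dd\Htwo+C\ell^{-2}a|W_F| .
\]
For $\ell\geq\ell_0$, with $\ell_0$ absolute, this is at most $\frac{c_1}2\int_\Sigma|A|^2+\frac a2|W_F|$. This proves \eqref{eq:quant}.
\end{proof}

\section{Total mean curvature of thin layers}\label{sec:H}

In this section we prove Proposition~\ref{prop:H}. To leading order, the mean curvatures of the two faces of a layer add up to minus the Laplacian of its thickness, and this Laplacian integrates to zero. The thickness may vary by an amount of order $\ell$, so we must check that the errors are still quadratic in the curvature.

\begin{proof}[Proof of Proposition~\ref{prop:H}]
We may assume $\Sigma=\partial F\neq\emptyset$. Set
\[
R\defeq\ell^2,\qquad\eta\defeq\ell^{-3},\qquad z(x)\defeq\dist\big(x,\{y\in\Sigma\colon|A(y)|\geq\eta\}\big)\in[0,\infty].
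\]
For $x\in\Sigma$ let $L(x)\defeq\inf\{s>0\colon x-s\nu(x)\in\Sigma\}$ be the length of the inner normal chord. We divide $\Sigma$ into the three sets
\[
\Sigma_0\defeq\{z>30R,\ L<4\ell\},\qquad\Sigma_1\defeq\{z\leq30R\},\qquad\Sigma_2\defeq\{z>30R,\ L\geq4\ell\}.
\]
All constructions below commute with translations by $\Gamma$.

\textit{Step one: sheets.} Let $x\in\Sigma$ satisfy $z(x)>10R$. Choose coordinates $y=(y',y_3)$ in which $x=0$ and $\nu(x)=e_3$, and let $\mathcal C\defeq\{|y'|<20\ell,\ |y_3|<20\ell\}$. We claim that $\Sigma\cap\mathcal C$ is covered by finitely many disjoint graphs over $\{|y'|<20\ell\}$, contained in $\Sigma$ and of slope at most $C/\ell$. We call them sheets.

Let $y\in\Sigma\cap\mathcal C$. We have $|A|<\eta$ within distance $9R$ of $y$, and $\eta R=1/\ell$. Hence $\Sigma$ contains a graph $\Sigma_y$ through $y$ over the disc of radius $2R$ in the tangent plane at $y$, with slope at most $C/\ell$ and height at most $C\ell$. Suppose the tangent planes at $x$ and $y$ make an angle larger than $C'/\ell$, with $C'$ a large constant. Follow $\Sigma_y$ for a distance $R$ in both senses along the steepest direction of its plane. This path goes from one side of $\Sigma_x$ to the other, so the two graphs meet. As $\Sigma$ is embedded, they are tangent at the common point. The angle is then at most $C/\ell$, which is a contradiction.

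So each $\Sigma_y$ contains a graph over $\{|y'|<20\ell\}$ of slope at most $C/\ell$. Two such graphs that meet must coincide, and the claim follows. Note that the height of each sheet oscillates by at most $C$, and that the regions between consecutive sheets lie alternately in $F$ and in its complement.

\textit{Step two: the exceptional sets.} We show that
\begin{equation}\label{eq:exc}
\Htwo(\Sigma_1)\leq C\ell^{18}\int_\Sigma|A|^2\dd\Htwo,\qquad\Htwo(\Sigma_2)\leq\frac5\ell|W_F| .
\end{equation}
By \eqref{eq:reg}, near any point where $|A|\geq\eta$ we have $|A|\geq\eta/2$ on a disc of radius $c\eta$. Hence
\[
\int_{\Sigma\cap B_{31R}(x)}|A|^2\dd\Htwo\geq c\eta^4\qquad\text{for }x\in\Sigma_1 .
\]
Integrate this over one period of $\Sigma_1$, exchange the order of integration using periodicity, and apply the area bound in \eqref{eq:reg}. Since $R^3\eta^{-4}=\ell^{18}$, we get the first inequality.

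Now let $x\in\Sigma_2$, and use the coordinates of step one. The sheet through $x$ lies in $\{|y_3|\leq\eta|y'|^2\}$, and all lower sheets lie in $\{y_3\leq-4\ell+C\}$. So the open ball of radius $3\ell/2$ centered at $-\frac32\ell e_3$ is contained in $F$. Therefore $\tau_-(x)\geq3\ell/2$, and $J_x\geq\frac12$ on $(-3\ell/2,0)$. By \eqref{eq:rays},
\[
|W_F|\geq\frac12\Big(\frac\ell2-\frac\pi2\Big)\Htwo(\Sigma_2),
\]
which gives the second inequality.

\textit{Step three: pairing the faces.} Let $U\defeq\{x\in\Sigma\colon z(x)>10R,\ L(x)<8\ell\}$. By step one, $U$ is relatively open and $L$ is continuous on it. For $x\in U$ let $S_x$ be the first sheet below $x$. Let $D$ be the distance function to $S_x$, and let $\Pi(x)$ be the point of $S_x$ nearest to $x$. This point is unique because $\ell\eta$ is small. Put $u(x)\defeq D(x)$. Then $u$ is $C^2$ and $\Pi$ is $C^1$ on $U$, and
\[
L-C\leq u\leq L .
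\]
The segment from $x$ to $y=\Pi(x)$ is normal to $S_x$. It is thus almost vertical, and its interior lies between the two sheets. Hence $x=y-L(y)\nu(y)$ and $u(x)=L(y)$. In particular $\Pi$ is injective.

Conversely, let $y\in\Sigma_0$ and $x=y-L(y)\nu(y)$. Step one, applied at $y$, shows that the inner normal ray from $x$ first meets $\Sigma$ on the sheet through $y$, after a distance at most $L(y)+C$. Therefore
\begin{equation}\label{eq:onto}
x\in U,\qquad\Pi(x)=y,\qquad z(x)>29R,\qquad u(x)<4\ell .
\end{equation}

From now on $\nabla$, $\nabla^2$ and $\Delta$ are the intrinsic operators of $\Sigma$. Fix $x\in U$ and $y=\Pi(x)$, and let $\vartheta$ be the angle between $\nu(x)$ and $-\nu(y)$. The Euclidean gradient of $D$ at $x$ is $-\nu(y)$. Its Euclidean Hessian $M$ vanishes on $\nu(y)$ and equals $-A(y)(I-uA(y))^{-1}$ on $\nu(y)^\perp$. Consequently
\begin{gather*}
|\nabla u|=\sin\vartheta\leq C/\ell,\qquad\Delta u=\tr M-M\nu(x)\cdot\nu(x)-H(x)\cos\vartheta,\\
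\operatorname{Jac}\Pi=\frac{\cos\vartheta}{\det(I-uA(y))}\geq\frac12 .
\end{gather*}
Write $\omega\defeq|A|+|A\circ\Pi|$. We have $\tr M=-H(y)+O(\ell\omega^2)$ and $|M\nu(x)\cdot\nu(x)|\leq C\omega\sin^2\vartheta$. Also $\operatorname{Jac}\Pi=1+O(\ell\omega+\sin^2\vartheta)$. It follows that
\begin{equation}\label{eq:lap}
\big|\Delta u+H+(H\circ\Pi)\operatorname{Jac}\Pi\big|\leq C\big(\ell\omega^2+\omega|\nabla u|^2\big),\qquad|\nabla^2u|\leq C\omega .
\end{equation}
Since $\Pi$ is injective, we also have $\int_U\omega^2\leq C\int_\Sigma|A|^2$.

\textit{Step four: integration.} Choose Lipschitz functions $\xi,\zeta\colon[0,\infty]\to[0,1]$ such that
\begin{gather*}
\xi=0\text{ on }[0,11R],\qquad\xi=1\text{ on }[20R,\infty],\qquad|\xi'|\leq1/R,\\
\zeta=1\text{ on }[0,5\ell],\qquad\zeta=0\text{ on }[6\ell,\infty],\qquad|\zeta'|\leq1/\ell .
\end{gather*}
Let $h\defeq\xi(z)\zeta(u)$ on $U$ and $h\defeq0$ on $\Sigma\setminus U$. Then $h$ is Lipschitz and has compact support in $U$ modulo $\Gamma$. Moreover $h=1$ near $\Sigma_0$, and
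\[
|\nabla h|\leq C\ell^{-2}\chi_{\Sigma_1\cup\Sigma_2}.
\]

We first bound the slope of the layer. Apply the divergence theorem to the field $h^4u|\nabla u|^2\nabla u$, and use $u\leq8\ell$, to get
\[
\int h^4|\nabla u|^4\leq C\ell\int h^4|\nabla^2u||\nabla u|^2+C\ell\int h^3|\nabla h||\nabla u|^3 .
\]
By Young's inequality and \eqref{eq:lap},
\begin{equation}\label{eq:GN}
\int h^4|\nabla u|^4\leq C\ell^2\int_\Sigma|A|^2+C\ell^{-4}\Htwo(\Sigma_1\cup\Sigma_2).
\end{equation}
Another integration by parts gives
\[
\Big|\int h^2\Delta u\Big|=2\Big|\int h\nabla h\cdot\nabla u\Big|\leq C\ell^{-3}\Htwo(\Sigma_1\cup\Sigma_2).
\]

Define $\tilde h\defeq h\circ\Pi^{-1}$ on $\Pi(U)$ and $\tilde h\defeq0$ elsewhere. Multiply the first inequality in \eqref{eq:lap} by $h^2$, integrate, and change variables in the term containing $H\circ\Pi$. Using $h^2\omega|\nabla u|^2\leq\omega^2+h^4|\nabla u|^4$ and \eqref{eq:GN}, we find
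\[
\Big|\int_\Sigma(h^2+\tilde h^2)H\Big|\leq C\ell^2\int_\Sigma|A|^2+C\ell^{-3}\Htwo(\Sigma_1\cup\Sigma_2).
\]
By \eqref{eq:onto}, $h=\tilde h=1$ on $\Sigma_0$. On $\Sigma_1$ we have $|H|\leq C$, and on $\Sigma_2$ we have $|H|\leq2\ell^{-3}$. Hence
\[
\Big|\int_\Sigma H\Big|\leq C\ell^2\int_\Sigma|A|^2+C\Htwo(\Sigma_1)+C\ell^{-3}\Htwo(\Sigma_2),
\]
and \eqref{eq:exc} completes the proof.
\end{proof}

\begin{thebibliography}{RPW}

\bibitem[ACC]{ACC} E.~Acerbi, C.-N.~Chen and Y.~S.~Choi, \emph{Stability of lamellar configurations in a nonlocal sharp interface model}, SIAM J. Math. Anal. \textbf{54} (2022).

\bibitem[AFM]{AFM} E.~Acerbi, N.~Fusco and M.~Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. \textbf{322} (2013), 515--557.

\bibitem[BDT]{BDT} L.~Bronsard, K.~DeMason and I.~Topaloglu, \emph{The liquid drop model with a Yukawa potential: existence of minimizers and sharp stability of the ball}, arXiv:2608.19340.

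\bibitem[BMP]{BMP} L.~Bronsard, B.~Merlet and M.~Pegon, \emph{Non-spherical minimizers in the generalized liquid drop model for Yukawa and truncated Coulomb potentials}, arXiv:2510.11893.

\bibitem[CDR]{CDR} X.~Cheng, S.~Daneri and E.~Runa, \emph{On the existence of minimizers for the generalized liquid drop model}, arXiv:2610.40500.

\bibitem[CG]{CG} O.~Chodosh and M.~Gianocca, \emph{No compromise in the liquid drop model}, arXiv:2608.11517.

\bibitem[CL]{CL} M.~Cicalese and G.~P.~Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. \textbf{206} (2012), 617--643.

\bibitem[DR1]{DR1} S.~Daneri and E.~Runa, \emph{Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension}, Arch. Ration. Mech. Anal. \textbf{231} (2019), 519--589.

\bibitem[DR2]{DR2} S.~Daneri and E.~Runa, \emph{Pattern formation for a local/nonlocal interaction functional arising in colloidal systems}, SIAM J. Math. Anal. \textbf{52} (2020), 2531--2560.

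\bibitem[DR3]{DR3} S.~Daneri and E.~Runa, \emph{Exact periodic stripes for a local/nonlocal minimization problem with volume constraint}, arXiv:2106.08135.

\bibitem[DR4]{DR4} S.~Daneri and E.~Runa, \emph{A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions}, arXiv:2406.13773.

\bibitem[GS]{GS} A.~Giuliani and R.~Seiringer, \emph{Periodic striped ground states in Ising models with competing interactions}, Comm. Math. Phys. \textbf{347} (2016), 983--1007.

\bibitem[HK]{HK} E.~Heintze and H.~Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 451--470.

\bibitem[Mag]{Mag} F.~Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MS]{MS} M.~Morini and P.~Sternberg, \emph{Cascade of minimizers for a nonlocal isoperimetric problem in thin domains}, SIAM J. Math. Anal. \textbf{46} (2014), 2033--2051.

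\bibitem[PW]{PW} L.~E.~Payne and H.~F.~Weinberger, \emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity}, J. Math. Anal. Appl. \textbf{2} (1961), 210--216.

\bibitem[Peg]{Peg} M.~Pegon, \emph{Large mass minimizers for isoperimetric problems with integrable nonlocal potentials}, arXiv:2003.01165.

\bibitem[PR]{PR} M.~A.~Peletier and M.~R\"oger, \emph{Partial localization, lipid bilayers, and the elastica functional}, Arch. Ration. Mech. Anal. \textbf{193} (2009), 475--537.

\bibitem[RPW]{RPW} D.~G.~Ravenhall, C.~J.~Pethick and J.~R.~Wilson, \emph{Structure of matter below nuclear saturation density}, Phys. Rev. Lett. \textbf{50} (1983), 2066--2069.

\bibitem[Reg]{Reg} D.~Reggiani, \emph{Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies}, arXiv:2610.08485.

\bibitem[ST]{ST} P.~Sternberg and I.~Topaloglu, \emph{On the global minimizers of a nonlocal isoperimetric problem in two dimensions}, Interfaces Free Bound. \textbf{13} (2011), 155--169.

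\end{thebibliography}

\end{document}
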